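# A recursion for micro-packets of real reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arancibia Robert, Barchini and Mezo computed micro-packets for real groups of type $\mathrm G_2$. We give a recursion, written in terms of roots, cross actions and Cayley transforms, that computes microlocal multiplicities for real reductive groups of any type. It applies to a class of micro-packets that contains every Arthur packet. We also prove that an irreducible representation of a compact real form lies in every micro-packet attached to its component of the parameter space. This corrects the list of micro-packets for $\mathrm G_2$.

## 1. Introduction

The irreducible representations of a real reductive group are partitioned into L-packets. Adams, Barbasch and Vogan [ABV] enlarged each L-packet to a *micro-packet*, attached a stable distribution to it, and defined Arthur packets as special micro-packets. Their definition uses characteristic cycles, which are hard to compute. Arancibia Robert, Barchini and Mezo [ABM] carried out the computation in type $\mathrm G_2$, relying on the nilpotent orbits and the Springer correspondence of that group. Our goal is a formula valid in all types.

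We first fix notation. Let $G$ be a connected complex reductive group with an inner class of real forms. An L-parameter amounts to a pair $(y,\lambda)$, where $y\in{}^\vee G^\Gamma-{}^\vee G$, the element $\lambda\in{}^\vee\mathfrak g$ is semisimple, $y^2=\exp(2\pi i\lambda)$, and $[\lambda,\mathrm{Ad}(y)\lambda]=0$ [ABV, Proposition 5.6]. Let $H$ be the adjoint group of the connected centralizer of $y^2$ in ${}^\vee G$. Let $\theta$ be the involution of $H$ induced by $y$, and put $K=(H^\theta)^\circ$. The non-negative eigenspaces of $\mathrm{ad}\,\lambda$ form a parabolic subalgebra $\mathfrak p\subset\mathfrak h$. Let $Y$ be its variety of conjugates, $X$ the full flag variety of $H$, and $p:X\to Y$ the projection.

The connected component of the geometric parameter space that contains our parameter is a homogeneous bundle with fibre $Y$ [ABV, Propositions 6.16 and 6.24]. A complete geometric parameter $\xi$ on this component gives an irreducible representation $\pi(\xi)$, a Kottwitz sign $e(\xi)$, and a perverse sheaf $P(\xi)$ on $Y$ whose support has dimension $d(\xi)$. Each $K$-orbit in $Y$ determines an L-parameter. Since we take $K$ connected, several orbits may determine the same one, which is harmless.

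For a $K$-orbit $Q$, let $\Lambda_Q$ be the closure of its conormal bundle and $\mathrm{Eu}_Q$ the local Euler obstruction of $\overline Q$. Let $\chi^{\rm mic}_Q(P)$ be the multiplicity of $\Lambda_Q$ in the characteristic cycle $CC(P)$. Let $\chi^{\rm loc}(P)$ be the stalkwise Euler characteristic, with value $\chi^{\rm loc}_Q(P)$ on $Q$. Kashiwara's index formula [Ka] reads
$$\chi^{\rm loc}(P)=\sum_Q(-1)^{\dim Q}\chi_Q^{\rm mic}(P)\,\mathrm{Eu}_Q.\tag{1}$$
The micro-packet $\Pi_Q^{\rm mic}$ is the set of representations occurring in the stable distribution
$$\eta_Q^{\rm mic}=\sum_\xi e(\xi)(-1)^{d(\xi)-\dim Q}\chi_Q^{\rm mic}(P(\xi))\,\pi(\xi).\tag{2}$$
By [ABV, Lemma 18.15], the stable sum of the standard representations attached to $Q$ is
$$\eta_Q^{\rm loc}=\sum_\xi e(\xi)(-1)^{d(\xi)}\chi_Q^{\rm loc}(P(\xi))\,\pi(\xi).\tag{3}$$
The coefficients in (3) are given by Kazhdan–Lusztig–Vogan polynomials. To compute a micro-packet it therefore suffices to expand (2) in terms of (3).

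In Section 3 we define rational functions $c_{S,S'}$, indexed by pairs of $K$-orbits in $X$, and compute them by a triangular recursion. Let $S$ be the open orbit in $p^{-1}(Q)$. Theorem 4.2 states that
$$\eta^{\rm mic}_Q=\sum_{S'}c_{S,S'}(h)\,\eta^{\rm loc}_{p(S')}\tag{4}$$
whenever $Q$ has what we call a *grading* $h$. **Our main result, Theorem 5.2, is that (4) holds for every Arthur parameter of every real reductive group, with $h=(\lambda+\theta\lambda)/2$.** In this case the recursion runs on rational numbers, with one division for each orbit. Proposition 5.3 gives two further families of graded orbits.

Theorem 6.1 requires no grading. It computes $CC(P(\xi))$ when $\pi(\xi)$ is a representation of a compact form, and shows that every conormal bundle occurs. In Section 7 we apply these results to $\mathrm G_2$. The representation of the compact form belongs to all ten packets of [ABM, Theorem 7.1], although it is listed there in only one.

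We do not obtain a formula for all micro-packets of all groups. At the end of Section 7 we show that (4) cannot hold for every orbit, whatever the choice of $h$.

Several approaches to Arthur packets precede ours.

- Character formulas are known for unipotent packets of complex groups [BV] and for Adams–Johnson packets [AR]. For classical groups the packets can be studied by twisted endoscopy [AAM].
- Unipotent packets are governed by associated varieties [ABV, Chapter 27], for which there is an algorithm [AV]. The recent papers [AIMV] and [Ya] reduce general Arthur packets to unipotent ones by cohomological and parabolic induction.
- For $p$-adic groups, Ciubotaru and Okada [CO] determine microlocal Arthur packets from (1) and the Fourier transform. This is the work closest in aim to ours.

The recursion below uses none of these tools. Its ingredients come from the study of Schubert cells: the operators of [AM], the Chevalley formula of [Su] and [AMSS], and its recursive use in [MNS]. The vanishing argument of Section 4 is in the spirit of Rimányi's restriction equations [Ri]. Multiplicities of other kinds are computed from torus weights in [GK] and [HH].

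## 2. $K$-orbits of the flag variety

We recall some standard facts from [RS] and prove one inequality.

Let $\mathfrak t$ be the abstract Cartan subalgebra of $\mathfrak h$, with Killing form $(\ ,\ )$. For $x\in X$ we have $\mathfrak t=\mathfrak b_x/\mathfrak n_x$, and the roots of $\mathfrak n_x$ are the positive ones. Let $\rho^\vee$ be half the sum of the positive coroots. Write $\mathfrak h=\mathfrak k\oplus\mathfrak s$ for the eigenspace decomposition of $\theta$, and write $S\le S'$ for $S\subset\overline{S'}$.

Let $x$ lie in a $K$-orbit $S$. The algebra $\mathfrak b_x$ contains a $\theta$-stable Cartan subalgebra, so $\theta$ induces an involution $\theta_S$ of $\mathfrak t$. This involution depends only on $S$. Let $\mathfrak t_S$ be its fixed space and $\mathfrak t_S^\perp\subset\mathfrak t^*$ the annihilator. The Lie algebra of a maximal torus $T_x$ of the stabilizer $K_x$ projects isomorphically onto $\mathfrak t_S$, and we identify the two.

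The conormal space of $S$ at $x$ is $N^*=\mathfrak n_x\cap\mathfrak s$. Throughout, $\beta$ runs over the $T_x$-weights of $N^*$ and $\tau$ over those of the tangent space of $S$, with multiplicity. Each $\beta$ is the restriction of a root $\gamma>0$ with $\theta_S\gamma>0$. It is therefore positive on $\rho^\vee+\theta_S\rho^\vee$, and in particular non-zero.

For a simple root $\alpha$, let $\pi_\alpha:X\to X_\alpha$ be the corresponding $\mathbb P^1$-fibration, and put $Z=\pi_\alpha^{-1}\pi_\alpha(S)$. There are three cases [RS, 4.3].

- If $\alpha$ is compact imaginary for $S$, then $Z=S$.
- If $\alpha$ is complex, then $Z=S\sqcup(s_\alpha\times S)$ and $\theta_{s_\alpha\times S}=s_\alpha\theta_Ss_\alpha$. One of the two orbits meets each fibre in a point. The orbit $S$ is the open one exactly when $\theta_S\alpha<0$.
- Otherwise $Z=Z^\circ\sqcup D$, where $Z^\circ$ is an orbit for which $\alpha$ is real, and $D$ meets each fibre in two points. The set $D$ consists of two orbits (type I) or one (type II). For these, $\alpha$ is non-compact imaginary and the involution is $s_\alpha\theta_{Z^\circ}$.

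Call $\alpha$ a *descent* of $S$ if $\theta_S\alpha<0$. A descent is complex or real. An orbit without descents consists of $\theta$-stable Borel subalgebras and is closed.

Let $\mathcal F$ be the space of $K$-invariant complex functions on $X$. Define an operator $s_\alpha=\pi_\alpha^*\pi_{\alpha*}-1$ on $\mathcal F$, where $\pi_{\alpha*}$ integrates with respect to the Euler characteristic. Then
$$s_\alpha1_S=\begin{cases}1_S&\alpha\text{ compact imaginary},\\ 1_{s_\alpha\times S}&\alpha\text{ complex},\\ 1_{D\setminus S}+1_{Z^\circ}&\alpha\text{ non-compact imaginary of type I},\\ 1_S+2\cdot1_{Z^\circ}&\alpha\text{ non-compact imaginary of type II},\\ -1_S&\alpha\text{ real}.\end{cases}\tag{5}$$

The next lemma is a form of Langlands' inequality on exponents.

**Lemma 2.1.** *Let $\omega\in\mathfrak t$ be real and dominant, and let $p_\omega$ be the projection from $X$ to the partial flag variety defined by $\omega$. If $S\le S'$ and $p_\omega(S)\ne p_\omega(S')$, then*
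$$(\omega-\theta_{S'}\omega,\ \omega+\theta_S\omega)>0.$$

*Proof.* Write $\theta_S=w_S\theta_0$, where $\theta_0$ preserves the positive roots and $w_S\in W$ is the relative position of $\mathfrak b_x$ and $\theta\mathfrak b_x$. Then $w_S\le w_{S'}$ in the Bruhat order. Put $\omega'=\theta_0\omega$.

The double coset $W_\omega w_SW_{\omega'}$ records the $H$-orbit of the pairs $(\mathfrak q,\theta\mathfrak q)$ with $\mathfrak q\in p_\omega(S)$. In this $H$-orbit, the pairs of the form $(\mathfrak q,\theta\mathfrak q)$ are the fixed points of the involution $(\mathfrak q,\mathfrak q')\mapsto(\theta\mathfrak q',\theta\mathfrak q)$. The tangent spaces of the fixed locus are images of $\mathfrak k$, so its $K$-orbits are open in it. Since $p_\omega(S)$ lies in the boundary of $p_\omega(S')$, the double cosets of $w_S$ and $w_{S'}$ differ.

If $v<vs_\gamma$ with $\gamma>0$, then
$$(\omega,v\omega')-(\omega,vs_\gamma\omega')=\gamma(\omega')\,(\omega,v\gamma^\vee)\ge0,$$
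and equality forces $v$ and $vs_\gamma$ into the same double coset. Following a chain from $w_S$ to $w_{S'}$ gives $(\omega,\theta_S\omega)>(\omega,\theta_{S'}\omega)$. Hence the orthogonal projections $h=(\omega+\theta_S\omega)/2$ and $h'=(\omega+\theta_{S'}\omega)/2$ satisfy $|h|>|h'|$. It follows that $(\omega-h',h)=|h|^2-(h',h)>0$. ∎

## 3. Weyl group actions and Chern classes

Fix a maximal torus $T_K\subset K$. For $\varphi\in\mathcal F$, let $\mathrm{csm}(\varphi)\in H^*_{T_K}(X,\mathbb C)$ be the equivariant Chern–Schwartz–MacPherson class. It is linear in $\varphi$. We use three known properties, the first two from [Oh] and the third from [AMSS].

- **(C1)** The map $\mathrm{csm}$ commutes with proper push-forward. On a smooth variety it sends the function $1$ to the total Chern class of the tangent bundle.
- **(C2)** For a smooth map $\pi$ with relative tangent bundle $T_\pi$, one has $\mathrm{csm}(\pi^*\varphi)=c(T_\pi)\,\pi^*\mathrm{csm}(\varphi)$.
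- **(C3)** Let $\mathbb C^\times$ scale the fibres of $T^*X$ with weight $-\hbar$. Restrict the $T_K\times\mathbb C^\times$-equivariant class of $\Lambda_S$ to the zero section and set $\hbar=1$. The result is $(-1)^{\dim S}\mathrm{csm}(\mathrm{Eu}_S)$.

In each orbit $S$ choose $x$ and $T_x$ with $T_x\subset T_K$. Restriction to $x$ turns an equivariant class into a polynomial on $\mathfrak t_S$. By (C3), $\mathrm{csm}(1_{S'})|_x=0$ unless $S\le S'$, and
$$\mathrm{csm}(1_S)|_x=\prod_\tau(1+\tau)\prod_\beta(-\beta)\neq0.\tag{6}$$
In particular, $\mathrm{csm}$ is injective on $\mathcal F$. Define rational functions on $\mathfrak t_S$ by
$$c_{S,S'}=\frac{\mathrm{csm}(1_{S'})|_x}{\mathrm{csm}(1_S)|_x}.$$

We identify a weight $\mu$ with the first Chern class of the line bundle on whose fibre at each point $x$ the algebra $\mathfrak b_x$ acts by $\mu$, and we extend this linearly to $\mathfrak t^*$. Thus $\mu|_x$ is the restriction of $\mu$ to $\mathfrak t_S$, and $c_1(T_{\pi_\alpha})=-\alpha$.

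**Proposition 3.1.** *For each orbit $S$ there is a unique linear map $E_S:\mathfrak t_S^\perp\to\mathcal F$ such that*
$$\mu\cdot\mathrm{csm}(1_S)=\mathrm{csm}(E_S(\mu)).$$
*Its values are supported on $\overline S\setminus S$. It is determined by the following rules, in which $D=\pi_\alpha^{-1}\pi_\alpha(S)\setminus S$.*

1. *If $S$ has no descent, then $E_S=0$.*
2. *If $\alpha$ is a complex descent, then*
$$E_S(\mu)=s_\alpha E_{s_\alpha\times S}(s_\alpha\mu)-\langle\mu,\alpha^\vee\rangle\,1_{s_\alpha\times S}.$$
3. *If $\alpha$ is a real descent and $\langle\mu,\alpha^\vee\rangle=0$, then*
$$E_S(\mu)=\tfrac12(s_\alpha-1)\sum_{S'\subset D}E_{S'}(\mu).$$
4. *If $\alpha$ is real and is the only descent, then $E_S(\alpha)=-1_D$.*

*Proof.* Uniqueness follows from the injectivity of $\mathrm{csm}$. We prove existence and the rules by induction on $\dim S$.

The operator $\partial=\pi_\alpha^*\pi_{\alpha*}$ on cohomology is the usual divided difference. It satisfies
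$$\partial(\mu f)=(s_\alpha\mu)\,\partial f-\langle\mu,\alpha^\vee\rangle f.$$
Put $\sigma=(1-\alpha)\partial-1$. By (C1) and (C2), $\mathrm{csm}(s_\alpha\varphi)=\sigma\,\mathrm{csm}(\varphi)$. The identity for $\partial$ gives
$$\mu\cdot\sigma f=\sigma\big((s_\alpha\mu)f\big)-\langle\mu,\alpha^\vee\rangle f.\tag{7}$$

*Rule 1.* The class $\mathrm{csm}(1_S)$ is pushed forward from the closed orbit $S$, and $\mu$ restricts to zero in $H_K^*(S,\mathbb C)\subset\mathbb C[\mathfrak t_S]$.

*Rule 2.* We have $1_S=s_\alpha1_{s_\alpha\times S}$ and $s_\alpha\mu\in\mathfrak t^\perp_{s_\alpha\times S}$. Apply (7).

*Rule 3.* By (5), $1_S=\frac12(s_\alpha-1)1_D$ in both types. For $S'\subset D$ we have $\theta_{S'}\mu=s_\alpha\theta_S\mu=-\mu$, so $E_{S'}(\mu)$ is defined. By (7), multiplication by $\mu$ commutes with $\sigma$.

*Rule 4.* Here $\theta_S$ negates $\alpha$ and sends every other simple root to a positive root different from $\alpha$. It therefore preserves the roots of the minimal parabolic subalgebra of type $\alpha$. So $\pi_\alpha(S)$ is closed, $Z=S\sqcup D$ is smooth and closed, and $D$ is a smooth divisor in $Z$.

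A maximal torus of the stabilizer of a fibre of $Z\to\pi_\alpha(S)$ fixes exactly the two points of $D$ in that fibre. At both points, $[D]$ and $c_1(T_{\pi_\alpha})$ restrict to the tangent weight of the fibre. Hence $[D]=-\alpha$ in $H^2_K(Z,\mathbb C)$. On $Z$, adjunction and (C1) give $(1+[D])\,\mathrm{csm}(1_D)=[D]\,\mathrm{csm}(1_Z)$. This is equivalent to $\mathrm{csm}(1_D)=-\alpha\cdot\mathrm{csm}(1_S)$.

It remains to see that the rules reach all of $\mathfrak t_S^\perp$. This is clear when there is no descent or there is a complex descent. If there are two real descents, rule 3 applies on two distinct hyperplanes of $\mathfrak t_S^\perp$, and these span it. If the only descent is real, rules 3 and 4 apply on complementary subspaces. Finally, each right-hand side is supported on orbits in $\overline S$ of dimension less than $\dim S$. ∎

**Corollary 3.2.** *We have $c_{S,S}=1$, and $c_{S,S'}=0$ unless $S\le S'$. For $\mu\in\mathfrak t_{S'}^\perp$,*
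$$\mu(h)\,c_{S,S'}(h)=\sum_{S\le S''<S'}E_{S'}(\mu)(S'')\;c_{S,S''}(h)\tag{8}$$
*as rational functions of $h\in\mathfrak t_S$. These relations determine all the $c_{S,S'}$.*

*Proof.* Restrict Proposition 3.1 to $x$. If $S<S'$, then $\mu=(\rho^\vee-\theta_{S'}\rho^\vee,\,\cdot\,)$ does not vanish identically on $\mathfrak t_S$, by Lemma 2.1. ∎

## 4. Local Euler obstructions and microlocal multiplicities

We now evaluate the functions $c_{S,S'}$ at special points.

**Proposition 4.1.** *Let $h\in\mathfrak t_S$ satisfy $\beta(h)\ne0$ for all $\beta$. Then every $c_{S,S''}$ is regular at $h$. If in addition $\nu\in N^*$ satisfies $[h,\nu]=\nu$ and $(x,\nu)\notin\Lambda_{S'}$, then*
$$\sum_{S''}c_{S,S''}(h)\,\mathrm{Eu}_{S'}(S'')=0.$$

*Proof.* Let $S'$ be any orbit. The restriction of the equivariant class of $\Lambda_{S'}$ to the fixed point $(x,0)$ is the $T_x\times\mathbb C^\times$-equivariant class of its tangent cone $C$ at that point [Br, Section 4].

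Decompose the tangent space of $X$ at $x$, as a $T_x$-module, into $V\oplus N$ with $V$ tangent to $S$. Choose a complement $\mathfrak m$ to $\mathfrak k_x$ in $\mathfrak k$ and a submanifold $\Sigma$ through $x$ tangent to $N$. The map $(m,z)\mapsto\exp(m)z$ is a local analytic isomorphism $\mathfrak m\times\Sigma\to X$, under which every orbit is a product with $\mathfrak m$. Hence
$$C=V\times\{0\}\times C'\subset V\oplus V^*\oplus(N\oplus N^*).$$
The cone $C'$ is stable under $T_x\times\mathbb C^\times$ because $C$ is. Therefore $[C]=\prod_\tau(-\tau-\hbar)\cdot[C']$, where $[C']$ is a polynomial on $\mathfrak t_S\times\mathbb C$. By (C3) and (6),
$$\sum_{S''}c_{S,S''}(h)\,\mathrm{Eu}_{S'}(S'')=\pm\frac{[C'](h,1)}{\prod_\beta\beta(h)}$$
as rational functions. The functions $\mathrm{Eu}_{S'}$ form a basis of $\mathcal F$, so the first assertion follows.

Now suppose $(x,\nu)\notin\Lambda_{S'}$. Since $\Lambda_{S'}$ is conic, there is a function $g$ over a neighbourhood of $x$ that is a homogeneous polynomial on the fibres, vanishes on $\Lambda_{S'}$, and satisfies $g(x,\nu)\ne0$. Its initial form at $(x,0)$ is $g(x,\cdot)$. Thus the point $(0,\nu)\in N\oplus N^*$ is not in $C'$.

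Let $A$ be the connected stabilizer of this point in $T_x\times\mathbb C^\times$. The class $[C']$ vanishes on the complement of $C'$, so its restriction to the $A$-fixed point $(0,\nu)$ is zero. This means that the polynomial $[C']$ vanishes on the Lie algebra of $A$. That Lie algebra contains $(h,1)$, because $[h,\nu]=\nu$. ∎

Let $Q\subset Y$ be an orbit and $S$ the open orbit in $p^{-1}(Q)$. Then $N^*$ is also the conormal space of $Q$ at $p(x)$. Call $\nu\in N^*$ *regular* if $(p(x),\nu)$ lies in no $\Lambda_{Q'}$ with $Q'\ne Q$. The regular vectors form a non-empty open subset of $N^*$, stable under $K_{p(x)}$.

We call $h\in\mathfrak t_S$ a *grading* of $Q$ if it acts invertibly on $N^*$ and $[h,\nu]=\nu$ for some regular $\nu$. The pairs $(x,T_x)$ are all $K$-conjugate, so this notion does not depend on their choice.

**Theorem 4.2.** *If $h$ is a grading of $Q$, then (4) holds, and for every $\xi$*
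$$\chi_Q^{\rm mic}(P(\xi))=(-1)^{\dim Q}\sum_{S'}c_{S,S'}(h)\,\chi^{\rm loc}_{p(S')}(P(\xi)).\tag{9}$$

*Proof.* Consider the functional $\ell(\varphi)=\sum_{S''}c_{S,S''}(h)\,\varphi(p(S''))$ on $K$-invariant functions on $Y$. Let $S'$ be the open orbit over an orbit $Q'$. Since $p$ is smooth, $\mathrm{Eu}_{Q'}\circ p=\mathrm{Eu}_{S'}$, and $\Lambda_{S'}$ is the pull-back of $\Lambda_{Q'}$. Proposition 4.1 gives $\ell(\mathrm{Eu}_{Q'})=0$ for $Q'\ne Q$. In $\ell(\mathrm{Eu}_Q)$ only $S''=S$ contributes, so $\ell(\mathrm{Eu}_Q)=1$. Applying $\ell$ to (1) proves (9). Substituting (9) in (2) and using (3) proves (4). ∎

## 5. Computing Arthur packets

Let $(y,\lambda)$ be an L-parameter, $Q$ the orbit of $\mathfrak p$, and $S$ the open orbit over $Q$. We write $\lambda$ also for its image in $\mathfrak h$ and for the corresponding dominant element of $\mathfrak t$. Put
$$h=(\lambda+\theta\lambda)/2,\qquad\delta=(\lambda-\theta\lambda)/2.$$
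Let $\mathfrak h_{a,b}$ be the subspace on which $\mathrm{ad}\,h=a$ and $\mathrm{ad}\,\delta=b$. Only pairs with $a\pm b\in\mathbb Z$ occur, and $\theta\mathfrak h_{a,b}=\mathfrak h_{a,-b}$. Therefore
$$\mathfrak p\cap\theta\mathfrak p=\bigoplus_{a\ge|b|}\mathfrak h_{a,b},\qquad N^*=\mathfrak s\cap\bigoplus_{a\ge|b|+1}\mathfrak h_{a,b}.\tag{10}$$

**Lemma 5.1.** *There are a point $x\in S$ over $\mathfrak p$ and a maximal torus $T_x\subset K_x$ whose Lie algebra contains $h$. The image of $h$ in $\mathfrak t_S$ is $(\lambda+\theta_S\lambda)/2$.*

*Proof.* Write $\mathfrak p\cap\theta\mathfrak p=\mathfrak h_{0,0}\oplus\mathfrak u$, where $\mathfrak u$ is the sum of the terms with $a>0$. This is a $\theta$-stable Levi decomposition. Take any $x\in S$ over $\mathfrak p$ and a $\theta$-stable Cartan subalgebra $\mathfrak c\subset\mathfrak b_x$. Then $\mathfrak c$ lies in $\mathfrak p\cap\theta\mathfrak p$ and projects isomorphically onto a Cartan subalgebra of $\mathfrak h_{0,0}$. So it contains a unique element of $h+\mathfrak u$, which must be $\theta$-fixed.

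Since $\mathrm{ad}\,h$ has positive eigenvalues on $\mathfrak u^\theta$, the group $\exp\mathfrak u^\theta$ acts transitively on $h+\mathfrak u^\theta$. After moving $x$ by this group, we have $h\in\mathfrak c$. Then $\mathfrak c\subset\mathfrak h_{0,0}$, so $\mathfrak c$ contains the central elements $\lambda$ and $\theta\lambda$ of $\mathfrak h_{0,0}$. The element $\lambda$ is dominant for $\mathfrak b_x$ because $\mathfrak b_x\subset\mathfrak p$. Take $T_x=\exp\mathfrak c^\theta$. ∎

**Theorem 5.2.** *Let $\psi$ be an Arthur parameter of $G$, let $(y,\lambda)$ be its L-parameter, and let $Q$ and $S$ be as above. Put*
$$h=\tfrac12(\lambda+\theta_S\lambda),\qquad\mu_{S'}=(\lambda-\theta_{S'}\lambda,\,\cdot\,)\in\mathfrak t_{S'}^\perp.$$
*Then $\mu_{S'}(h)>0$ for all $S'>S$. Define numbers $c_{S'}$ by $c_S=1$ and*
$$c_{S'}=\frac1{\mu_{S'}(h)}\sum_{S\le S''<S'}E_{S'}(\mu_{S'})(S'')\,c_{S''}\qquad(S'>S).$$
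*The stable distribution of the Arthur packet $\Pi_\psi=\Pi_Q^{\rm mic}$ is*
$$\eta_\psi=\sum_{S'\ge S}c_{S'}\,\eta^{\rm loc}_{p(S')}.$$
*The multiplicity of $\pi(\xi)$ in the packet is*
$$\chi_Q^{\rm mic}(P(\xi))=(-1)^{\dim Q}\sum_{S'\ge S}c_{S'}\,\chi^{\rm loc}_{p(S')}(P(\xi)).$$

*Proof.* We first show that $h$ is a grading. By (10) it acts invertibly on $N^*$.

Let $(y_0,\lambda_0)$ be the pair attached to $\psi|_{W_\mathbb R}$. By [ABV, (22.8)],
$$y=y_0\,\psi(\mathrm{diag}(i,-i)),\qquad\lambda=\lambda_0+\lambda_1,\qquad\lambda_1=d\psi(\mathrm{diag}(\tfrac12,-\tfrac12)).$$
The element $\lambda+\theta\lambda-2\lambda_1$ has real eigenvalues on $\mathfrak h$. It equals $\lambda_0+\mathrm{Ad}(y_0)\lambda_0$, which has imaginary eigenvalues because $\psi(W_\mathbb R)$ is bounded. Being semisimple, it is zero in $\mathfrak h$. Hence $h=\lambda_1$ and $\delta=\lambda_0$ in $\mathfrak h$. In particular, $\delta$ commutes with $d\psi(\mathfrak{sl}_2)$.

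Put $\nu=d\psi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then $\nu\in\mathfrak h_{1,0}$ and $\theta\nu=-\nu$. By the representation theory of $\mathfrak{sl}_2$, the map $\mathrm{ad}\,\nu:\mathfrak h_{a,b}\to\mathfrak h_{a+1,b}$ is onto for $a\ge0$. Since $\mathrm{ad}\,\nu$ exchanges $\mathfrak k$ and $\mathfrak s$, (10) gives $[\mathfrak k\cap\mathfrak p,\nu]=N^*$ (compare [ABV, Proposition 22.9]). The $K_{p(x)}$-orbit of $\nu$ is thus open in $N^*$, so $\nu$ is regular. By Lemma 5.1, $h$ is a grading of $Q$.

If $S'>S$, then $p(S')\ne Q$, because $S$ is dense in $p^{-1}(Q)$. Lemma 2.1 with $\omega=\lambda$ gives $\mu_{S'}(h)>0$. All the $c_{S,S'}$ are regular at $h$, so (8) shows that $c_{S'}=c_{S,S'}(h)$. Now apply Theorem 4.2. ∎

Gradings also exist for parameters that are not of Arthur type.

**Proposition 5.3.**

(a) *If $\mathfrak p$ has abelian nilradical, then every orbit in $Y$ has a grading. Thus (4) computes all the micro-packets attached to $Y$.*

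(b) *In Theorem 5.2, suppose that $\psi$ is trivial on $\mathbb C^\times\subset W_\mathbb R$. Then $h$ is also a grading of the orbit $S$ in $X$. Thus (4) computes the micro-packet of $S$ at regular infinitesimal character.*

*Proof.* (a) The parabolic is defined by a dominant $\omega$ on which the roots take only the values $0,\pm1$. For any $Q$, with open orbit $S$ above it, $(\omega+\theta_S\omega)/2$ acts on $N^*$ as the identity.

(b) Let $F$ be the fibre of $p$ over $\mathfrak p$. Consider the pairs in $(S\cap F)\times N^*$ that lie in no $\Lambda_{S'}$ with $S'\ne S$. They form a non-empty open set, invariant under the stabilizer of $\mathfrak p$ in $K$. The orbit of $\nu$ under this group is dense in $N^*$, so the set contains a pair $(x,\nu)$. Since $\delta=0$, the element $h=\lambda$ is central in a Levi subalgebra of $\mathfrak p$. It therefore lies in $\mathfrak k_x$ and projects to $\lambda\in\mathfrak t_S$. ∎

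For Schubert varieties, the setting of (a) was studied in [BF].

## 6. Representations of compact real forms

Suppose that $G$ is semisimple and that $\pi(\xi)$ is an irreducible representation of a compact real form. Its parameter is discrete, with $\lambda$ regular and integral. So $Y=X$, and $\xi$ is a rank one local system on an orbit $O$ with $\theta_O=-1$. This orbit is open and has finite stabilizers. Put $n=\dim X=\dim K$, and let $\Phi:T^*X\to\mathfrak k^*$ be the moment map. Characteristic cycles of the dual principal series were considered in [Ch].

**Theorem 6.1.** *The cycle $CC(P(\xi))$ is the fundamental cycle of the scheme $\Phi^{-1}(0)$. In particular, $\pi(\xi)\in\Pi_S^{\rm mic}$ for every $K$-orbit $S\subset X$. If $h$ is a grading of $S$, then*
$$\chi_S^{\rm mic}(P(\xi))=\frac{\prod_\gamma(1+\gamma(h))}{\prod_\beta\beta(h)},\tag{11}$$
*where $\gamma$ runs over the $T_x$-weights of $\mathfrak k_x$.*

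*Proof.* Standard representations of a compact group are irreducible, so $\pi(\xi)$ occurs in no standard representation other than itself. By (3), $\chi^{\rm loc}(P(\xi))=(-1)^n1_O$. Characteristic cycles depend only on $\chi^{\rm loc}$ and are preserved by duality. Hence $CC(P(\xi))=CC(Rj_*\mathbb C_O[n])$, where $j:O\hookrightarrow X$. By [Gi, Theorem 3.2], on an open set where $O$ is given by $f\neq0$, this cycle is the limit as $t\to0$ of the graphs of $t\,df/f$.

The wedge product of the vector fields of a basis of $\mathfrak k$ is a $K$-invariant section of $\bigwedge^nTX$ that vanishes exactly off $O$. On an open set $U$, write it as $f\varepsilon$ with $\varepsilon$ a frame. Define $a:U\to\mathfrak k^*$ by $\mathrm{Lie}_v\varepsilon=\langle a,v\rangle\varepsilon$. Invariance gives $v(f)/f=-\langle a,v\rangle$. Consider the scheme
$$\mathcal Z=\{(z,\nu,t)\in T^*U\times\mathbb C:\ \Phi(z,\nu)+t\,a(z)=0\}.$$
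Over $O$, its fibre $\mathcal Z_t$ is the reduced graph of $t\,df/f$.

Let $z$ lie in an orbit $S\ne O$, and take $v=\rho^\vee+\theta_S\rho^\vee\in\mathfrak k_z$. Then $\langle\Phi(z,\nu),v\rangle=0$. On the other hand, $\langle a(z),v\rangle$ is, up to sign, the trace of $v$ on the tangent space of $X$ at $z$, and so equals
$$\pm\sum_{\gamma>0}\gamma(v)=\pm2\sum_{\gamma>0,\ \theta_S\gamma>0}\mathrm{ht}(\gamma).$$
This is non-zero because $N^*\ne0$. So for $t\ne0$ the fibre $\mathcal Z_t$ has no points over $z$.

The fibre $\mathcal Z_0=\Phi^{-1}(0)$ is supported on the union of all the $\Lambda_S$. Thus every fibre has dimension $n$. As $\mathcal Z$ is cut out by $n$ equations in a smooth variety of dimension $2n+1$, it is a complete intersection, flat over $\mathbb C$. The limit of the graphs is therefore the cycle of $\mathcal Z_0$. This proves the first two assertions.

The equivariant class of $\Phi^{-1}(0)$ is the Euler class of $\mathfrak k^*$ twisted by $-\hbar$. By (1) and (C3), $\mathrm{csm}(1_O)|_x$ is the product of $1+\gamma$ over the $T_x$-weights $\gamma$ of $\mathfrak k$. Dividing by (6) and applying (9) gives (11). ∎

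For example, take ${}^\vee G=\mathrm E_8$ and the unipotent parameter of the nilpotent orbit $\mathrm E_8(a_7)$ with $\theta=\mathrm{Ad}\exp(\pi ih)$. The eigenvalues $0,1,\dots,5$ of $\mathrm{ad}\,h$ have multiplicities $40,40,30,20,10,4$. So $\dim K=120$, and $\theta$ is the split involution. By Proposition 5.3(b) and (11), at any regular integral infinitesimal character the representation of compact $\mathrm E_8$ occurs in $\Pi_S^{\rm mic}$ with multiplicity
$$\frac{3^{30}\,5^{10}}{3^{20}\,5^4}=922{,}640{,}625.$$

## 7. Micro-packets for $\mathrm G_2$

Let $H=\mathrm G_2$ and $K=\mathrm{SL}_2\times_{\mu_2}\mathrm{SL}_2$. Let $\alpha_1$ and $\alpha_2$ be the short and long simple roots of $H$. We label the orbits $S_0,\dots,S_9$ and the complete parameters $\xi_0,\dots,\xi_{12}$ as in [ABM]. The orbits have dimensions $2,2,2,3,3,4,4,5,5,6$. By [ABM, Section 2.2], the sets $\pi_\alpha^{-1}\pi_\alpha(S)$ are
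$$\alpha_1:\ \{1\},\{0,2,4\},\{3,6\},\{5,8\},\{7,9\};\qquad\alpha_2:\ \{2\},\{0,1,3\},\{4,5\},\{6,7\},\{8,9\}.$$
Write $[i]$ for $1_{S_i}$. Proposition 3.1 gives the following table.

| $j$ | $\mu$ | $E_{S_j}(\mu)$ |
|---|---|---|
| 3 | $\alpha_2$ | $-[0]-[1]$ |
| 4 | $\alpha_1$ | $-[0]-[2]$ |
| 5 | $\alpha_1+\alpha_2$ | $-[1]-[2]-[3]-[4]$ |
| 6 | $3\alpha_1+\alpha_2$ | $-[1]-[2]-3[3]-[4]$ |
| 7 | $3\alpha_1+2\alpha_2$ | $-[0]-[2]+2[3]-[5]-[6]$ |
| 8 | $2\alpha_1+\alpha_2$ | $-[0]-[1]-[5]-[6]$ |
| 9 | $4\alpha_1+2\alpha_2$ | $-2[3]-[4]+[5]+[6]-[7]$ |

**Proposition 7.1.** *For $j\le5$ and $j=9$ the closure $\overline{S_j}$ is smooth. The remaining Euler obstructions $\mathrm{Eu}_j=\mathrm{Eu}_{S_j}$ take the following values on $S_0,\dots,S_9$:*
$$\begin{aligned}\mathrm{Eu}_6&=(1,-1,1,1,1,0,1,0,0,0),\\ \mathrm{Eu}_7&=(0,0,2,0,1,1,1,1,0,0),\\ \mathrm{Eu}_8&=(1,1,1,2,1,1,2,0,1,0).\end{aligned}$$

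*Proof.* For $j\le4$ the closure is a closed orbit or a $\mathbb P^1$-bundle over a closed orbit, and $\overline{S_9}=X$.

The closures of $S_5$ and $S_7$ are pulled back from the quadric $X_{\alpha_2}\subset\mathbb P^6$. As a $K$-module, $\mathbb C^7$ is the orthogonal sum $\mathrm{Sym}^2U\oplus(U\otimes U')$, where $U$ and $U'$ are planes. The quadric has one orbit of each dimension $1,\dots,5$. The proper orbit closures are therefore:

- the conic $C\subset\mathbb P(\mathrm{Sym}^2U)$;
- the quadric surface $R\subset\mathbb P(U\otimes U')$;
- the smooth scroll $\bigcup_u\mathbb P(\mathbb Cu^2\oplus u\otimes U')$;
- the join of $C$ and $R$.

The join is smooth away from $C\cup R$. Transversally to $C$ it is the cone over $R$, and transversally to $R$ it is the cone over $C$. At the vertex of the cone over a smooth projective variety, the Euler obstruction is the Euler characteristic of the complement of a generic hyperplane section. Here this gives $4-2=2$ and $2-2=0$. This settles $j=5$ and $j=7$.

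The functions $\mathrm{Eu}_6$ and $\mathrm{Eu}_8$ are constant on the fibres of $\pi_{\alpha_1}$. For $S_6$, the short root $\alpha_1+\alpha_2$ is non-compact imaginary. Its root vector $\nu$ is not in $\Lambda_{S_8}$, because the conormal vectors of $S_8$ are conjugate to multiples of a long root vector. Take $h\in\mathfrak t_{S_6}=\ker(3\alpha_1+\alpha_2)$ with $(\alpha_1+\alpha_2)(h)=1$. Then (8) gives $c_{S_6,S_8}(h)=-2$, and Proposition 4.1 gives $\mathrm{Eu}_8(S_6)=2$.

The orbits $S_1$ and $S_4$ lie over the two subregular unipotent parameters [ABM, Section 8]. By Proposition 5.3(b), both are graded by the element $h$ with $\alpha_1(h)=0$ and $\alpha_2(h)=1$. From (8) we obtain
$$\begin{aligned}(c_{S_1,S_j}(h))_j&=(0,1,0,-1,0,0,2,-2,-3,3),\\ (c_{S_4,S_j}(h))_j&=(0,0,0,0,1,-1,-1,1,2,-2).\end{aligned}$$
Both rows annihilate $\mathrm{Eu}_6$ and $\mathrm{Eu}_8$, which determines the remaining values. ∎

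The values of $\mathrm{Eu}_8$ correct the corresponding column of the first matrix in [ABM, Section 9].

Write $\pi_i=\pi(\xi_i)$, so that $\pi_{12}$ is the representation of the compact form.

**Theorem 7.2.** *At regular integral infinitesimal character, $\Pi^{\rm mic}_{S_i}$ consists of the representations that occur in row $i$ of the following table.*

| $i$ | $\eta^{\rm mic}_{S_i}$ |
|---|---|
| 0 | $\pi_0+\pi_{12}$ |
| 1 | $\pi_1+2\pi_6+\pi_{10}+3\pi_{12}$ |
| 2 | $\pi_2+\pi_{11}+\pi_{12}$ |
| 3 | $\pi_3+\pi_7-2\pi_{12}$ |
| 4 | $\pi_4+\pi_8-2\pi_{12}$ |
| 5 | $\pi_5+\pi_{12}$ |
| 6 | $\pi_6-\pi_8+\pi_{10}+2\pi_{12}$ |
| 7 | $\pi_7-\pi_{11}-\pi_{12}$ |
| 8 | $\pi_8-\pi_{10}-\pi_{12}$ |
| 9 | $\pi_9+\pi_{10}+\pi_{11}+\pi_{12}$ |

*Proof.* The coefficients of $\pi_0,\dots,\pi_{11}$ come from the characteristic cycles computed in [ABM, Sections 3–5]. The cycle of $P(\xi_{12})$ is not computed there. As in Section 6, $\chi^{\rm loc}(P(\xi_{12}))=[9]$, and Proposition 7.1 gives
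$$[9]=\mathrm{Eu}_9-\mathrm{Eu}_8-\mathrm{Eu}_7+2\mathrm{Eu}_6+\mathrm{Eu}_5-2\mathrm{Eu}_4-2\mathrm{Eu}_3+\mathrm{Eu}_2+3\mathrm{Eu}_1+\mathrm{Eu}_0.$$
The symmetric space of split $\mathrm G_2$ has dimension $8$, so $e(\xi_{12})=(-1)^4=1$. Now apply (1) and (2). ∎

The compact form has no representations with singular or non-integral infinitesimal character, so this correction does not affect those cases.

Finally, the hypothesis of Theorem 4.2 cannot be removed. On the line $\mathfrak t_{S_6}$, relation (8) gives $c_{S_6,S_8}=3\,c_{S_6,S_7}$ identically. Proposition 7.1, however, gives
$$\eta^{\rm mic}_{S_6}=\eta^{\rm loc}_{S_6}-\eta^{\rm loc}_{S_7}-2\eta^{\rm loc}_{S_8}+2\eta^{\rm loc}_{S_9}.$$
So $\eta^{\rm mic}_{S_6}$ is neither a value nor a limit of values of the right-hand side of (4).

## References

[AAM] J. Adams, N. Arancibia Robert, P. Mezo, *Equivalent definitions of Arthur packets for real classical groups*, arXiv:2108.05788.

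[ABM] N. Arancibia Robert, L. Barchini, P. Mezo, *Micro-packets for real groups of type $\mathrm G_2$*, arXiv:2510.25580 (October 2025).

[ABV] J. Adams, D. Barbasch, D. Vogan, *The Langlands classification and irreducible characters for real reductive groups*, Progr. Math. 104, Birkhäuser, 1992.

[AIMV] J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, *The unitarity of Arthur packets for real reductive groups*, arXiv:2606.01609.

[AM] P. Aluffi, L. Mihalcea, *Chern–Schwartz–MacPherson classes for Schubert cells in flag manifolds*, Compos. Math. 152 (2016).

[AMSS] P. Aluffi, L. Mihalcea, J. Schürmann, C. Su, *Shadows of characteristic cycles, Verma modules, and positivity of Chern–Schwartz–MacPherson classes of Schubert cells*, Duke Math. J. 172 (2023).

[AR] N. Arancibia Robert, *Characteristic cycles, micro local packets and packets with cohomology*, Trans. Amer. Math. Soc. 375 (2022).

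[AV] J. Adams, D. Vogan, *Associated varieties for real reductive groups*, Pure Appl. Math. Q. 17 (2021).

[BF] B. Boe, J. Fu, *Characteristic cycles in Hermitian symmetric spaces*, Canad. J. Math. 49 (1997).

[Br] M. Brion, *Equivariant Chow groups for torus actions*, Transform. Groups 2 (1997).

[BV] D. Barbasch, D. Vogan, *Unipotent representations of complex semisimple groups*, Ann. of Math. 121 (1985).

[Ch] J.-T. Chang, *Large components of principal series and characteristic cycles*, Proc. Amer. Math. Soc. 127 (1999).

[CO] D. Ciubotaru, E. Okada, *Microlocal Arthur packets as a quasi-canonical basis of stable distributions*, arXiv:2610.16931.

[Gi] V. Ginsburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).

[GK] W. Graham, V. Kreiman, *Cominuscule points and Schubert varieties*, Ann. Inst. Fourier 71 (2021).

[HH] T. Hausel, N. Hitchin, *Very stable Higgs bundles, equivariant multiplicity and mirror symmetry*, Invent. Math. 228 (2022).

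[Ka] M. Kashiwara, *Index theorem for a maximally overdetermined system of linear differential equations*, Proc. Japan Acad. 49 (1973).

[MNS] L. Mihalcea, H. Naruse, C. Su, *Hook formulae from Segre–MacPherson classes*, arXiv:2203.16461.

[Oh] T. Ohmoto, *Equivariant Chern classes of singular algebraic varieties with group actions*, Math. Proc. Cambridge Philos. Soc. 140 (2006).

[Ri] R. Rimányi, *Thom polynomials, symmetries and incidences of singularities*, Invent. Math. 143 (2001).

[RS] R. Richardson, T. Springer, *The Bruhat order on symmetric varieties*, Geom. Dedicata 35 (1990).

[Su] C. Su, *Equivariant quantum cohomology of cotangent bundle of $G/P$*, Adv. Math. 289 (2016).

[Ya] J. Yang, *The Arthur-packet support equality for real reductive groups*, arXiv:2609.19197.
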